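\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Homology of the hyperelliptic Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The braid group on $2g+1$ strands acts on the first homology of a hyperelliptic curve of genus $g$. Up to an infinite cyclic factor, the kernel of this action is the hyperelliptic Torelli group. We prove that its $k$-th integral homology group is finitely generated for $g\ge 2(k+1)^2$. In the same range we show that every congruence subgroup of odd level has the rational homology of the whole braid group. The proof rests on rank one local systems on configuration spaces of the curve with its ramification points removed.
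\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\C$ be the closed unit disk and let $P=\{p_1,\dots,p_n\}$ be a set of $n=2g+1$ interior points. As $P$ varies, the curves
$$
\Sigma=\{(u,w)\in D\times\C \mid w^2=(u-p_1)\cdots(u-p_n)\}
$$
form a family whose monodromy is a symplectic representation of the braid group $\Br_n$. Our subject is its kernel
$$
\BI_n=\ker\big(\Br_n\to\Sp(H_1(\Sigma;\Z))\big).
$$
This is the kernel of the unreduced Burau representation at $t=-1$, a description which also defines $\BI_n$ for even $n$. One has $\BI_{2g+1}\cong\SI_g\times\Z$ (see \cite{BM}), where $\SI_g$ is the hyperelliptic Torelli group of the closed surface of genus $g$. The latter is the fundamental group of a component of the branch locus of the period map on Torelli space.

We want to decide whether the homology groups of $\SI_g$ are finitely generated. Finiteness questions for this group were raised by Hain \cite{Hain}; see also \cite[\S3]{Mar}. The group $\SI_2$ is free of infinite rank \cite{Mess}, and $\SI_g$ is generated by the twists about symmetric separating curves \cite{BMP}. Its cohomological dimension is $g-1$ and $H_{g-1}(\SI_g;\Z)$ has infinite rank \cite{BCM}; the group $H_2(\SI_3;\Z)$ is studied further in \cite{Spi}. Whether $H_2(\SI_g;\Z)$ is finitely generated for $g\ge4$ is recorded as open in \cite{Kor}, and we know of no pair with $2\le k\le g-2$ for which the question on $H_k(\SI_g;\Z)$ had been decided.

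For the full Torelli group, Gaifullin \cite{Gai} recently proved that $H_k$ is finitely generated for $k\le g-2$. He uses the complex of homologous curves. That complex has no direct hyperelliptic counterpart, since disjoint nonseparating symmetric curves are never homologous when $g\geq 2$.

We prove two results.

\begin{thm}[see Theorems \ref{thm:fg}, \ref{thm:alg}]\label{thm:A}
Let $k\ge1$ and $g\ge2(k+1)^2$.
\begin{enumerate}
\item The groups $H_k(\SI_g;\Z)$, $H_k(\BI_{2g+1};\Z)$ and $H_k(\BI_{2g+2};\Z)$ are finitely generated.
\item For some $e\geq 1$, the level $2^e$ subgroup of $\Sp_{2g}(\Z)$ acts on $H_k(\BI_{2g+1};\Q)$ through an algebraic representation of $\Sp_{2g}$.
\end{enumerate}
\end{thm}

Let $\Br_n[m]$ be the kernel of the action of $\Br_n$ on $H_1(\Sigma;\Z/m)$. The computation of its homology is another problem of \cite[\S3]{Mar}.

\begin{thm}[see Theorem \ref{thm:level}]\label{thm:B}
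Let $k\ge1$, $g\ge2(k+1)^2$ and $n=2g+1$. There is $e\ge1$ such that, for all $m\geq 1$,
$$
H_k(\Br_n[m];\Q)\cong H_k(\Br_n[\gcd(m,2^e)];\Q).
$$
In particular, for every odd $m$ this group is $\Q$ if $k=1$ and zero if $k\geq 2$.
\end{thm}

The prime $2$ is a true exception, as the computation of $H_1(\Br_n[4];\Q)$ in \cite{KM} shows. The result closest to Theorem \ref{thm:B} is due to Landesman and Levy \cite{LL}. Their work on Hurwitz spaces covers the stabilizers of a fixed number of vectors modulo an odd $m$, in a range which is linear but depends on these data. The analogous theorem for mapping class groups is due to Putman \cite{Put}. We do not expect our range to be optimal, and we make no claim about finite presentability.

The proof has three ingredients.

The first resembles an argument of Callegaro and Salvetti \cite{CS}. They remove the ramification locus from the family, pass by Mayer--Vietoris to rank one local systems on a configuration space with one distinguished point, and exploit the fact that an explicit Laurent polynomial kills the resulting homology. We use rank one local systems on a configuration space of $2k+1$ points of a fixed punctured curve, each standing for a pair of additional branch points. This gives one polynomial relation on every homology class supported in a smaller disk.

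The second is that the annihilator of such a class has more symmetries than the configuration space which produced the relation. As a result, powers of transvections act unipotently on the class. The use of arithmetic symmetry to constrain supports goes back, for Torelli groups, to \cite{DP}; see also \cite{CEP}.

The third is a pair of highly acyclic complexes, which reduce the general case to that of classes supported in a smaller disk. The final passage from unipotence to finite generation, through bounded generation, follows the strategy of \cite{Gai}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Notation and preliminaries}

Homology has integer coefficients unless others are shown. A complex is \emph{$d$-acyclic} if its reduced homology vanishes in degrees $\le d$. For standard facts on braids and mapping classes we refer to \cite{FM}.

Let $\iota$ be the involution $w\mapsto -w$ of $\Sigma$. Put $H=H_1(\Sigma)=H_1(\Sigma,\partial\Sigma)$, with its unimodular intersection form, and write $\Sp(H)[m]$ for the level $m$ subgroup. A braid acts on $H$ through its lift fixing $\partial\Sigma$. The group $\BI_n$ consists of pure braids \cite{Arn}, and the pure braid group maps onto $\Sp(H)[2]$ \cite{AC}.

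For $x\in H$ let $\tau_x(v)=v+2\pr vx x$; this is the square of a transvection. If $x_1,\dots,x_r$ are pairwise orthogonal, the $\tau_{x_i}$ commute and $\prod\tau_{x_i}^{a_i}$ depends only on $\sum a_i\,x_i\otimes x_i$. For $\pr zx=0$ put
$$
\varepsilon_{z,x}=\tau_{z+x}\tau_z^{-1}\tau_x^{-1}:\quad v\mapsto v+2\pr vz x+2\pr vx z .
$$
With a suitable sign convention, the Dehn twist about a curve enclosing an even number of points of $P$ acts as $\tau_c$, where $c$ is the class of a component of its preimage.

An \emph{odd disk} is a disk $D'\subset D$ whose boundary misses $P$ and which contains an odd number of points of $P$. The first homology $H(D')$ of its preimage is a unimodular sublattice of $H$. Braids supported in $D'$ act trivially on $H(D')^\perp$.

An \emph{arc} is an embedded path joining two distinct points of $P$ and otherwise missing $P$. Its preimage is a circle. We orient it and use the same letter for the arc and for its class in $H$. An \emph{arc system} $A$ is a set of arcs which are disjoint, endpoints included. They form a basis of an isotropic direct summand $L_A\subset H$. We put
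$$
h(A)=g-|A|,
$$
and we call \emph{free} the $2h(A)+1$ points of $P$ not lying on $A$.

\begin{df}
Let $Q_A$ be the pointwise stabilizer of $L_A$ in $\Sp(H)[2]$. Let $\Gamma_A$ be the group of pure braids which fix the arcs of $A$ up to isotopy and act on $H$ by an element of $Q_A$. Put $G_A=\Gamma_A\cap\BI_n$. When $A$ lies in an odd disk $D'$, we write $G_A(D')\subset G_A$ for the same group formed in $D'$.
\end{df}

Thus $G_\emptyset=\BI_n$. Choose an odd disk $D_A$ which contains the free points and misses $A$, and let $V=H(D_A)$. Then $L_A^\perp=V\oplus L_A$ and $Q_A=U_A\rtimes\Sp(V)[2]$, where $U_A$ consists of the elements acting trivially on $L_A^\perp/L_A$. If $A=\{z_1,\dots,z_s\}$, restriction to $V$ gives a central extension
\begin{equation}\label{eq:U}
1\to Z_A\to U_A\to V^s\to1 .
\end{equation}
Here $\varepsilon_{z_i,v}$ maps to the vector with $v$ in the $i$-th place and zeros elsewhere. The group $Z_A$ is free abelian, generated by the $\tau_{z_i}$ and the $\tau_{z_i\pm z_j}$, with either choice of sign for each pair.

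\begin{lem}\label{lem:onto}
The map $\Gamma_A\to Q_A$ is onto. Hence $Q_A$ acts on $H_*(G_A)$.
\end{lem}
\begin{proof}
The pure braids of $D_A$ realize $\Sp(V)[2]$. Twists about curves surrounding one arc, or two disjoint arcs, realize $\tau_{z_i}$, $\tau_{z_i\pm z_j}$, $\tau_u$ and $\tau_{z_i\pm u}$ for every arc $u$ in $D_A$. These curves can be chosen disjoint from $A$. The classes $u$ span $V$, so by \eqref{eq:U} we obtain all of $U_A$.
\end{proof}

\begin{lem}\label{lem:far}
Let $D'$ be an odd disk. Every element of $\Sp(H(D')^\perp)[2]$, extended by the identity on $H(D')$, is induced by a pure braid supported outside $D'$.
\end{lem}
\begin{proof}
Collapse $D'$ to a marked point. The double cover of the new disk has homology $H(D')^\perp$, so the given element is induced by a pure braid of the new disk. Lift this braid to a homeomorphism of $D$ which is the identity on $D'$. On the preimage of $D'$ it acts as the identity or as $\iota$. In the second case compose with the Dehn twist in an outer collar of $\partial D'$, which acts as $-1$ on $H(D')$ and trivially on $H(D')^\perp$.
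\end{proof}

\begin{df}
An automorphism $t$ of an abelian group $Y$ is \emph{unipotent at $y\in Y$} if $(t-1)^Ny=0$ for some $N$. It is \emph{locally $2$-unipotent} if for every $y\in Y$ some power $t^{2^e}$ is unipotent at $y$.
\end{df}

Local $2$-unipotence passes to invariant subgroups, quotients, sums and extensions. It also passes to inverses, to products of commuting automorphisms, and from $t^2$ to $t$.

\section{Homology of some configuration spaces}\label{sec:conf}

\subsection{Rank one local systems}
Let $X$ be a connected oriented open surface of finite type, with a free orientation preserving involution $\iota$. A \emph{diagonal} of $X^d$ is a subset $\{b_i=b_j\}$ or $\{b_i=\iota b_j\}$ with $i\ne j$. A rank one local system on $X$ over a commutative ring is \emph{live} if some loop has a monodromy $\lambda$ with $\lambda-1$ invertible.

\begin{lem}\label{lem:vanish}
Let $\cL_1,\dots,\cL_d$ be rank one local systems on $X$, at least $s$ of which are live. Let $M\subset X^d$ be the complement of a union of diagonals. Then
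$$
H_q(M;\cL_1\boxtimes\dots\boxtimes\cL_d)=0\qquad\text{for } 2q<s.
$$
\end{lem}
\begin{proof}
We argue by induction on the number of diagonals, for all $d$ and $s$ at once. Each $\cL_i$ has a chain complex $C_1\to C_0$ of free modules. If $\cL_i$ is live the differential is onto, so the complex is homotopy equivalent to a projective module in degree $1$. Taking the tensor product settles the case $M=X^d$.

In general write $M=M'\setminus M''$, where $M'$ is obtained by putting back one diagonal $\Delta$ and $M''=M'\cap\Delta$. A tubular neighbourhood of $M''$ gives an exact sequence, with local coefficients,
$$
H_{q-1}(M'')\to H_q(M)\to H_q(M').
$$
As $\iota$ is free, each of the other diagonals meets $\Delta\cong X^{d-1}$ in a diagonal or not at all. The local system on $\Delta$ is an external product with at least $s-2$ live factors. So both outer terms vanish for $2q<s$.
\end{proof}

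\subsection{Pushing pairs of branch points}\label{ss:push}
We fix the following data until the end of Section \ref{sec:first}. Let $k\ge1$ and $s=2k+1$. Let $D'$ be an odd disk with exactly $2s$ points of $P$ outside it, and let $A$ be an arc system in $D'$. Put $V=H(D')$, $V_0=V\cap L_A^\perp$ and $G'=G_A(D')$. Fix $x\in V_0$ and a class
$$
y\in\operatorname{im}\big(H_k(G')\to H_k(G_A)\big).
$$

Let $F=\{z_1,\dots,z_s\}$ be an arc system in $D\setminus D'$. Let $S$ be the interior of $D$ with the arcs of $A$ and the points of $P\cap D'$ removed. Let $X\to S$ be the unramified part of the double cover branched over $P\cap D'$ only. The surface $X$ is connected and the image of $H_1(X)$ in $V$ is $V_0$.

Regard small disks around $z_1,\dots,z_s$ as framed points of $S$. By the Birman exact sequence, the fundamental group of the space of $s$ distinct framed points of $S$ embeds in the pure braid group of $D$. Let $\Pi$ be the subgroup in which the loop of each point lifts to a loop in $X$. Since $S$ is planar,
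$$
\Pi=\pi_1\big(M\times(S^1)^s\big),
$$
where $M$ is the complement of all the diagonals in $X^s$. This space is aspherical and has the homotopy type of a finite complex.

An element of $\Pi$ acts on $\Sigma$, cut along the circles $z_i$, by pushing $2s$ holes along loops $\gamma_i$ and $\iota\gamma_i$. The two holes have opposite boundary classes $\pm z_i$, and $\iota$ acts as $-1$ on $V$. So the element fixes each $z_i$ and, for suitable orientations of the $z_i$, sends $v\in V$ to $v+2\sum_i\pr v{\gamma_i}z_i$. In particular $\Pi\subset\Gamma_A$. Moreover $\Pi$ contains twists about curves in $D\setminus D'$ which realize the generators of $Z_F$. Hence the image $U$ of $\Pi$ in $\Sp(H)$ is the preimage of $V_0^s$ in the extension \eqref{eq:U} for $F$. It contains the commuting elements
$$
g_i=\varepsilon_{z_i,x},\qquad i=1,\dots,s.
$$

\begin{prop}\label{prop:ann}
Some power of $f=(g_1-1)\cdots(g_s-1)$ annihilates $y$.
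\end{prop}
\begin{proof}
The group $U$ is finitely generated and nilpotent, so $R=\Z[U]$ is Noetherian. Let $I$ be the ideal generated by the elements $c-1$ with $c\in Z_F$. It has finitely many central generators, and $R/I=\Z[V_0^s]$ is commutative. Let $\cS$ be the class of finitely generated $R$-modules $E$ such that a power of $f$ kills $E/IE$.

This class is closed under quotients and extensions. It is also closed under submodules. Indeed, if $E\in\cS$, each $I^jE/I^{j+1}E$ is a quotient of a finite sum of copies of $E/IE$, so a power of $f$ kills $E/I^jE$. For $E'\subset E$, the Artin--Rees lemma for centrally generated ideals gives $E'\cap I^jE\subset IE'$ for large $j$. Thus $E'/IE'$ is a subquotient of $E/I^jE$.

Let $N$ be the kernel of $\Pi\to U$ and let $N'$ be the preimage of $Z_F$. The $R$-modules $H_q(N)$ and $H_q(N')$ are finitely generated. We claim that $H_q(N)\in\cS$ for $q\le k$. We have
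$$
H_q(N')=H_q\big(M\times(S^1)^s;R/I\big).
$$
The local system is pulled back from $X^s$, and after inverting $f$ it is an external product of $s$ live systems. As $2k<s$, Lemma \ref{lem:vanish} shows that $H_q(N')\in\cS$ for $q\le k$. Now use the spectral sequence of $R$-modules
$$
E^2_{pq}=H_p(Z_F;H_q(N))\Rightarrow H_{p+q}(N').
$$
By the Koszul complex, $E^2_{pq}$ is a subquotient of a finite sum of copies of $H_q(N)$. If the claim holds below $q$, the rows below the $q$-th lie in $\cS$, and so does $E^\infty_{0q}$. Hence so does $E^2_{0q}=H_q(N)/IH_q(N)$. The claim follows by induction.

The group $G'$ normalizes $\Pi$ and acts trivially on $H$. So $\Lambda=N\rtimes G'\subset G_A$ is normal in $\Pi\rtimes G'$ with quotient $U$, and the actions of $U$ and $G'$ on $H_*(N)$ commute. In the spectral sequence of $R$-modules
$$
H_p(G';H_q(N))\Rightarrow H_{p+q}(\Lambda)
$$
each term is a subquotient of a direct sum of copies of $H_q(N)$. Therefore every finitely generated submodule of $H_k(\Lambda)$ lies in $\cS$.

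Let $y'\in H_k(\Lambda)$ be a class which comes from $H_k(G')$ and maps to $y$. The generators of $Z_F$ are realized by elements of $\Pi$ commuting with $G'$, so $I$ kills $Ry'$. Since $Ry'\in\cS$, a power of $f$ kills $y'$. The map $H_k(\Lambda)\to H_k(G_A)$ is $U$-equivariant, so the same power kills $y$.
\end{proof}

\section{A first unipotence result}\label{sec:first}

\begin{lem}\label{lem:eichler}
Each $g_j^2$ is unipotent at $y$.
\end{lem}
\begin{proof}
Let $\mathfrak a$ be the annihilator of $y$ in $\Z[g_1^{\pm1},\dots,g_s^{\pm1}]$. The lattice $L_F$ is a Lagrangian direct summand of $V^\perp$. So for $i\ne j$ the substitution $z_i\mapsto z_i+2z_j$, with the other basis vectors fixed, extends to an element of $\Sp(V^\perp)[2]$. By Lemma \ref{lem:far} this element is induced by a braid in $\Gamma_A$ commuting with $G'$, so it fixes $y$. It conjugates $g_i$ to $g_ig_j^2$ and commutes with the other $g_l$. Thus $\mathfrak a$ is invariant under the substitution $g_i\mapsto g_ig_j^2$.

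Let $\mathfrak p\supset\mathfrak a$ be a prime ideal and suppose that $g_j^2-1\notin\mathfrak p$. Apply the substitution for every $i$ such that $g_i-1\in\mathfrak p$; these indices differ from $j$. This turns $f$ into a product of elements outside $\mathfrak p$. By Proposition \ref{prop:ann} a power of that product lies in $\mathfrak a$, a contradiction. So $g_j^2-1$ lies in the radical of $\mathfrak a$.
\end{proof}

\begin{lem}\label{lem:heis}
Let $\alpha,\beta,c$ be automorphisms of an abelian group, with $\alpha\beta=c\beta\alpha$ and with $c$ commuting with $\alpha$ and $\beta$. If $\alpha$ and $\beta$ are unipotent at an element $w$, then so is $c$.
\end{lem}
\begin{proof}
Put $R_0=\Z[c^{\pm1}]$ and $E=R_0[\alpha^{\pm1}]R_0[\beta^{\pm1}]w$. The $R_0$-module $R_0[\beta^{\pm1}]w$ is spanned by finitely many elements $\beta^jw$, and each $R_0[\alpha^{\pm1}]\beta^jw=\beta^jR_0[\alpha^{\pm1}]w$ is finitely generated. So $E$ is finitely generated over $R_0$.

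Take a prime of $R_0$ in the support of $E$ and let $K$ be an algebraic closure of its residue field. The space $E\otimes_{R_0}K$ is finite dimensional and nonzero. The image $\bar w$ of $w$ generates it under $\alpha$ and $\beta$, so $\bar w\ne0$. On this space $c$ is a scalar, and $\beta$ maps the generalized $\lambda$-eigenspace of $\alpha$ to the generalized $c\lambda$-eigenspace. Hence the semisimple part $\alpha_0$ of $\alpha$ satisfies $\alpha_0\beta=c\beta\alpha_0$ and $\alpha_0\bar w=\bar w$. Applying $\alpha_0$ to $(\beta-1)^N\bar w=0$ gives $(c\beta-1)^N\bar w=0$. These two equations force $c=1$ in $K$. So $c-1$ lies in every prime of the support and is nilpotent on $E$.
\end{proof}

\begin{thm}\label{thm:first}
For $x$ and $y$ as in \S\ref{ss:push}, the element $\tau_x^{16}$ is unipotent at $y$.
\end{thm}
\begin{proof}
Choose arcs $z,z'$ in $D\setminus D'$ which meet only in one common endpoint, so that $\pr z{z'}=\pm1$. Each belongs to some system of $s$ arcs in $D\setminus D'$. By Lemma \ref{lem:eichler}, both $\varepsilon_{z,x}^2$ and $\varepsilon_{z',x}^2$ are unipotent at $y$. Since $z$ and $z'$ are orthogonal to $x$, the commutator of $\varepsilon_{z,x}$ and $\varepsilon_{z',x}$ is $v\mapsto v\pm8\pr vx x$. This is $\tau_x^{\pm4}$, which commutes with both. The commutator of the squares is therefore $\tau_x^{\pm16}$, and Lemma \ref{lem:heis} applies.
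\end{proof}

\section{Two highly acyclic complexes}

\subsection{Arcs orthogonal to a class}
Let $B$ be an arc system and let $x\in L_B^\perp$. We write $\cX(B,x)$ for the complex whose simplices are the isotopy classes of arc systems disjoint from $B$ and orthogonal to $x$.

We use the following theorem of \cite[\S3]{BFMWZ}: on a connected surface with $m$ marked interior points, the complex of isotopy classes of arc systems is $(\lfloor (m+1)/3\rfloor-2)$-connected. We combine it with the convexity idea behind the complex of cycles \cite{BBM,Hat,BCM}.

\begin{prop}\label{prop:X}
If $h(B)\ge2k+2$, then $\cX(B,x)$ is $(k-1)$-acyclic.
\end{prop}
\begin{proof}
Let $\cF$ be the set of smooth maps $\phi:\Sigma\to\R/\Z$ which represent the cohomology class $2\pr x\cdot$, satisfy $\phi\circ\iota=-\phi$, and vanish over $P\cup B\cup\partial D$. The difference of two such maps lifts to a unique anti-invariant real function. This lift vanishes on every connected $\iota$-invariant set on which both maps vanish. So $\cF$ is an affine space, and the maps vanishing over a given arc form an affine subspace.

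For every simplex $\sigma$ there is $\phi_\sigma\in\cF$ vanishing over $\sigma$. Indeed, $\pr x\cdot$ restricts to zero on the preimage of $P\cup B\cup\sigma\cup\partial D$. So it is represented by a map $u$ vanishing there, and we take $\phi_\sigma=u-u\circ\iota$.

For $\phi\in\cF$, the distance $|\phi|$ from $0$ descends to $D$. Let $\theta\in(0,\frac12)$ be a regular value and let $W=\{|\phi|\le\theta\}\subset D$. The double cover is trivial over $\{|\phi|=\theta\}$, the sheets being distinguished by $\phi=\pm\theta$. So each of these level curves encloses an even number of points. Hence the numbers $m_i$ of free points in the components of $W$ are even, except for the component containing $\partial D$. Let $\cX(W)$ be the complex of arc systems in $W\setminus B$, up to isotopy there. It is the join of the complexes of the components, and
$$
\sum_i\lfloor(m_i+1)/3\rfloor\ \ge\ \tfrac12\sum_i\lfloor m_i/2\rfloor\ =\ \tfrac12h(B)\ \ge\ k+1 .
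$$
So $\cX(W)$ is $(k-1)$-connected. Over an arc in $W$ the map $\phi$ misses the value $\frac12$, so the arc is orthogonal to $x$. We get a simplicial map $\cX(W)\to\cX(B,x)$. In particular the target is nonempty.

Now let $\zeta$ be a reduced cycle supported on a finite subcomplex $K\subset\cX(B,x)$ of dimension at most $k-1$. Choose representatives of the vertices of $K$ so that adjacent ones are disjoint. Send the barycentre of each simplex $\sigma$ to $\phi_\sigma$ and extend affinely over the barycentric subdivision. This gives a family $\phi_v\in\cF$, $v\in|K|$, such that $\phi_v$ vanishes over every arc whose barycentric coordinate at $v$ is maximal. Extend the family affinely to the cone $CK$.

Put $\delta=1/(6k+6)$. Take an iterated barycentric subdivision of $CK$ so fine that $|\phi_v-\phi_{v'}|<\delta$ on $\Sigma$ for adjacent vertices. Its vertices have colours $i\in\{0,\dots,k\}$, given by the last subdivision, and adjacent vertices have different colours. For $v$ of colour $i$ choose a regular value $\theta_v$ of $|\phi_v|$ between $(3i+1)\delta$ and $(3i+2)\delta$, and put $W_v=\{|\phi_v|\le\theta_v\}$. On each simplex $\rho$ the sets $W_v$ increase with the colour. Let $W_\rho$ be the largest. Then $\rho'\subset\rho$ implies $W_{\rho'}\subset W_\rho$.

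For each vertex $v$ lying in $|K|$ choose an arc $a(v)$ whose coordinate at $v$ is maximal. Then $a$ is a simplicial approximation to the identity of $K$, and $a(v)\subset W_v$. For $\rho\subset|K|$ regard $c(\rho)=a_*(\rho)$ as a chain of $\cX(W_\rho)$. The complexes $\cX(W_\rho)$ are $(k-1)$-acyclic. So, by induction on $\dim\rho\le k$, we can choose chains $c(\rho)$ of $\cX(W_\rho)$ for the remaining simplices, with $\partial c(\rho)$ equal to the image of $c(\partial\rho)$ in the augmented complex. Their images in $\cX(B,x)$ define a chain map on $CK$ extending $a_*$. Hence $\zeta$ is a boundary.
\end{proof}

\subsection{Tethers in prescribed homotopy classes}
Let $S$ be a connected oriented surface, let $J\subset\partial S$ be a nonempty finite union of disjoint intervals, and let $b_1,\dots,b_r$ be interior points. For each $i$ fix a nonempty set of homotopy classes of paths from $J$ to $b_i$, and call these paths \emph{admissible}. The homotopies take place in $S$ and may cross the points $b_j$.

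A \emph{tether} is an embedded admissible path from $J$ to some $b_i$ which misses the other $b_j$. Let $\cT$ be the complex whose simplices are the systems of disjoint tethers, up to isotopy fixing the $b_j$. The next proof adapts a surgery argument of \cite{BFMWZ}.

\begin{prop}\label{prop:T}
If $r\ge2d+3$, then $\cT$ is $d$-acyclic.
\end{prop}
\begin{proof}
Every homotopy class contains an embedded path missing the other points: start with any such path from the same interval and push $b_i$ along a loop. This settles the case $d=-1$, and we argue by induction on $d$. Removing from $S$ a half-disk attached along a subinterval of $J$ does not change the homotopy type. The resulting surface therefore carries data of the same kind, with the remaining points.

Let $\zeta$ be a reduced $d$-cycle. For a vertex $v$ write $\zeta=v*\eta+\zeta'$, where $\zeta'$ does not involve $v$. Then $\eta$ is a reduced $(d-1)$-cycle in the link of $v$. This link is the complex of $S$ cut along $v$, with $r-1$ points, so $\eta$ bounds in it. In this way we remove from $\zeta$ all the vertices ending at $b_1$, without changing its class.

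Fix a tether $u$ ending at $b_1$. Represent the vertices of $\zeta$ by tethers, adjacent ones being disjoint, which cross $u$ transversally at distinct interior points. Let $v$ be the tether through the crossing closest to $b_1$, and let $u_0$ be the part of $u$ from this crossing to $b_1$. Push $v$ along $u_0$ and across $b_1$. The resulting path $v'$ is a tether with one crossing fewer.

Write again $\zeta=v*\eta+\zeta'$. A thin half-disk around $v\cup u_0$ contains $v'$ and misses the tethers of $\eta$. Its complement has $r-2\ge2(d-1)+3$ points, so $\eta$ bounds a chain of tethers disjoint from both $v$ and $v'$. Hence $\zeta$ is homologous to $v'*\eta+\zeta'$. We repeat this with the chosen paths until no crossing is left. The cycle then lies in the link of $u$, so it is a boundary.
\end{proof}

\section{Unipotence of transvections}

\begin{lem}\label{lem:ss}
Let $1\to G\to\Gamma\to\langle\tau\rangle\to1$ be exact. Let $\Gamma$ act on a $(k-1)$-acyclic complex, so that the stabilizer of each simplex fixes it pointwise and maps onto $\langle\tau\rangle$. Let $H_k(G)\to Y$ be a $\tau$-equivariant homomorphism. Suppose that $\tau$ is locally $2$-unipotent
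\begin{enumerate}
\item on $H_{k-p}(G_\sigma)$, for every $p$-simplex $\sigma$ with $1\le p\le k$;
\item on the image of $H_k(G_v)$ in $Y$, for every vertex $v$.
\end{enumerate}
Then $\tau$ is locally $2$-unipotent on the image of $H_k(G)$ in $Y$.
\end{lem}
\begin{proof}
The $k$-th $G$-equivariant homology group of the complex maps onto $H_k(G)$. It is computed by the spectral sequence with $E^1_{pq}=\bigoplus_\sigma H_q(G_\sigma)$, summed over the $G$-orbits of $p$-simplices. The element $\tau$ acts on this spectral sequence and preserves each summand, on which it acts through the stabilizer of $\sigma$. By (1) it is locally $2$-unipotent on the cokernel of $\bigoplus_vH_k(G_v)\to H_k(G)$. Now apply (2).
\end{proof}

\begin{thm}\label{thm:unip}
Let $A$ be an arc system with $h(A)\ge2(k+1)^2$ and let $x\in L_A^\perp$. Then $\tau_x$ is locally $2$-unipotent on $H_k(G_A)$.
\end{thm}
\begin{proof}
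We use induction on $k$, for all disks and arc systems at once. The case $k=0$ is trivial. Let $k\ge1$ and $Y=H_k(G_A)$. For an arc system $B\supset A$ let $Y_B$ be the image of $H_k(G_B)$ in $Y$. We prove the following statement, which for $B=A$ is the theorem.
\begin{itemize}
\item[$(*)$] If $|B\setminus A|\le4k+1$ and $x\in L_B^\perp$, then $\tau_x$ is locally $2$-unipotent on $Y_B$.
\end{itemize}

\emph{Step 1: $|B\setminus A|=4k+1$ and $x=x_0+2v$, with $x_0\in H(D_B)$ primitive and $v\in L_B$.}
Note that $h(B)>2k^2$. For a path $p$ from $\partial D$ to a point of $P$, otherwise missing $P$, let $[p]\in H$ be the class of the difference of its two lifts. It is defined up to sign. The class $x$ has two properties.
\begin{itemize}
\item[(a)] We have $\pr x\gamma=1$ for some $\gamma\in L_B^\perp$.
\item[(b)] The number $\pr x{[p]}$ is even whenever $p$ ends at an endpoint of an arc of $B$.
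\end{itemize}
The first holds because $x_0$ is primitive. For the second, represent $x_0$ by a cycle over $D_B$. Modulo $2$, the number $\pr{x}{[p]}$ is the winding number of the projected cycle about the end of $p$, and this end lies outside $D_B$.

Call an odd disk $D'$ \emph{of type $j$} if $x\in H(D')$, the boundary of $D'$ misses $B$, and the marked points outside $D'$ are exactly the endpoints of $j$ arcs of $B\setminus A$. Write $G[D']=G_{B\cap D'}(D')$. The system $B\cap D'$ in $D'$ has the same value of $h$ as $B$. So, by the induction on $k$, the element $\tau_x$ is locally $2$-unipotent on $H_q(G[D'])$ for $q<k$. Properties (a) and (b) hold within $D'$: project $\gamma$ to $H(D')$, and prolong paths from $\partial D'$ to $\partial D$ outside $D'$.

We claim that $\tau_x$ is locally $2$-unipotent on the image of $H_k(G[D'])$ in $Y$, for every $D'$ of type $j\le2k+1$. The case $D'=D$ is then $(*)$. For $j=2k+1$ the claim follows from Theorem \ref{thm:first}, since $G[D']\subset G_A(D')$. We descend on $j$.

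Let $j\le2k$. Then $D'$ contains $r\ge2k+1$ arcs $z_1,\dots,z_r$ of $B\setminus A$. Collapse them to points $b_1,\dots,b_r$, and remove the arcs of $A$ and the free points of $B$. Call the resulting surface $S$, and let $J$ be an interval of its boundary. A path from $J$ to $b_i$ in general position gives a path $p$ to an endpoint of $z_i$. We declare it admissible if $\pr x{[p]}=0$. A homotopy in $S$, or a change of the endpoint, alters $\pm[p]$ by a combination of the $z_l$, so this is a condition on the homotopy class. Inserting a loop which lifts to a loop of class $\gamma$ alters $[p]$ by $\pm2\gamma$. So by (a) and (b) there are admissible paths to every $b_i$. By Proposition \ref{prop:T} the complex $\cT$ is $(k-1)$-acyclic.

Let $\Gamma$ be the preimage of $\langle\tau_x\rangle$ in the group $\Gamma_{B\cap D'}$ of the disk $D'$. It fixes $x$, so it acts on $\cT$. For a simplex $\sigma$, let $D_\sigma$ be the complement in $D'$ of a regular neighbourhood of $\partial D'$, the tethers of $\sigma$, and the arcs at which they end. The classes of these tethers and arcs are independent and span the orthogonal complement of $H(D_\sigma)$ in $H(D')$ over $\Q$. They are orthogonal to $x$. So $x\in H(D_\sigma)$, and $D_\sigma$ has type $j+\dim\sigma+1$. By Lemma \ref{lem:onto}, applied in $D_\sigma$, the stabilizer of $\sigma$ in $\Gamma$ maps onto $\langle\tau_x\rangle$.

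An element of this stabilizer is the product of a braid supported in $D_\sigma$ and powers of the twists around the tethered arcs. If it acts trivially on $H$, these powers are zero, as one sees on $H(D_\sigma)^\perp$. Thus the stabilizer of $\sigma$ in $G[D']$ is $G[D_\sigma]$. Lemma \ref{lem:ss} now proves the claim for $D'$.

\emph{Step 2: $|B\setminus A|=4k+1$ and $x\in L_B^\perp$ is arbitrary.}
Write $x=ax_0+v$ with $a\in\Z$, $x_0\in H(D_B)$ primitive and $v\in L_B$. Comparing tensor squares gives
$$
\tau_x^8=\tau_{x_0}^{8a^2-2}\;\tau_{x_0+2v}^{1+2a}\;\tau_{x_0-2v}^{1-2a}.
$$
The three factors commute and are locally $2$-unipotent on $Y_B$ by Step 1. Hence so is $\tau_x$.

\emph{Step 3: $|B\setminus A|\le4k$.}
We descend on $|B\setminus A|$. Here $h(B)\ge2k^2+2\ge2k+2$, so $\cX(B,x)$ is $(k-1)$-acyclic by Proposition \ref{prop:X}. The preimage of $\langle\tau_x\rangle$ in $\Gamma_B$ acts on it. By Lemma \ref{lem:onto} the stabilizer of a $p$-simplex $\sigma$ maps onto $\langle\tau_x\rangle$, with kernel $G_{B\cup\sigma}$. For $1\le p\le k$ we have
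$$
h(B\cup\sigma)\ge2k^2+1-p\ge2(k-p+1)^2 .
$$
So condition (1) of Lemma \ref{lem:ss} holds by the induction on $k$. Condition (2) is $(*)$ for systems with one more arc. The lemma gives $(*)$ for $B$.
\end{proof}

\section{Finite generation and congruence subgroups}

\subsection{Finite generation}
We use Tavgen's theorem \cite{Tav}: for $h\ge2$, the group $\Sp_{2h}(\Z)$ is a product of finitely many root subgroups.

\begin{thm}\label{thm:fg}
If $h(A)\ge2(k+1)^2$, then $H_k(G_A)$ is a finitely generated abelian group. In particular so are $H_k(\SI_g)$, $H_k(\BI_{2g+1})$ and $H_k(\BI_{2g+2})$ for $g\ge2(k+1)^2$.
\end{thm}
\begin{proof}
By induction we may assume that $H_j(G_A)$ is finitely generated for $j<k$. The arithmetic group $Q_A$ is of type $FP_\infty$ \cite{BS}, so these groups are $\Z Q_A$-modules of type $FP_\infty$. The group $\Gamma_A$ has finite index in a framed pure braid group, so it has a finite classifying space. Hence $H_*(G_A)$ is the homology of a complex $C_*$ of finitely generated free $\Z Q_A$-modules. Its cycles and boundaries fit into exact sequences
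$$
0\to B_j\to Z_j\to H_j(G_A)\to0,\qquad 0\to Z_{j+1}\to C_{j+1}\to B_j\to0 .
$$
They show successively that $Z_0,\dots,Z_k$ are of type $FP_\infty$. So $H_k(G_A)$ is finitely generated over $\Z Q_A$.

Call a subset $\Omega\subset Q_A$ \emph{tame} if $\Omega E$ spans a finitely generated group whenever $E\subset H_k(G_A)$ is a finitely generated subgroup. Finite sets are tame, and so are finite unions and products of tame sets. By Theorem \ref{thm:unip}, each $\langle\tau_x\rangle$ with $x\in L_A^\perp$ is tame. Hence so is each $\langle\varepsilon_{z,x}\rangle$ with $z,x\in L_A^\perp$ orthogonal, and by \eqref{eq:U} so is $U_A$.

Let $V=H(D_A)$. Tavgen's theorem gives $\Sp(V)=\langle u_1\rangle\cdots\langle u_N\rangle$, where each $u_i^2$ has the form $\tau_x$ or $\varepsilon_{z,x}$. Write $\langle u_i\rangle=\langle u_i^2\rangle\{1,u_i\}$ and move the finite factors to the right. Then $\Sp(V)[2]$ becomes a finite union of translates of products of conjugates of the groups $\langle u_i^2\rangle$, so it is tame. Thus $Q_A$ is tame and $H_k(G_A)$ is finitely generated.

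Taking $A=\emptyset$ gives the result for $\BI_{2g+1}\cong\SI_g\times\Z$, and hence for $\SI_g$. Finally, view $\SI_{g+1}$ as a normal subgroup of the mapping class group of a sphere with $2g+4$ marked points. Then $\BI_{2g+2}$ is the stabilizer in $\SI_{g+1}$ of the arc joining the two points outside its disk. All arcs on the sphere are equivalent under the mapping class group. So for a single arc $A$ in the disk with $2g+3$ points we have $G_A\cong\BI_{2g+2}\times\Z$, and here $h(A)=g$.
\end{proof}

\subsection{Congruence subgroups}
We need three results on $\Sp_{2g}(\Z)$, for $g\ge3$.
\begin{itemize}
\item[(i)] A finite dimensional representation over $\Q$ of a finite index subgroup agrees with an algebraic representation of $\Sp_{2g}$ on a smaller finite index subgroup \cite[\S16]{BMS}.
\item[(ii)] The level $m$ subgroup is generated by the $m$-th powers of the transvections along primitive vectors \cite{Men}.
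\item[(iii)] If $\Delta_1\subset\Delta_0$ have finite index and $E$ is an algebraic representation, then $H_p(\Delta_1;E)\to H_p(\Delta_0;E)$ is an isomorphism for $p\le g-2$ (\cite{Bor}, with the range from \cite{Tsh}).
\end{itemize}

\begin{thm}\label{thm:alg}
Let $k\ge1$, $g\ge2(k+1)^2$ and $n=2g+1$. There is $e\ge1$ such that, for all $q\le k$, the action of $\Sp(H)[2^e]$ on $H_q(\BI_n;\Q)$ is the restriction of an algebraic representation.
\end{thm}
\begin{proof}
The representation $\rho$ of $\Sp(H)[2]$ on $\bigoplus_{q\le k}H_q(\BI_n;\Q)$ is finite dimensional by Theorem \ref{thm:fg}. Let $\rho'$ be the algebraic representation given by (i). The elements $\tau_x$ with $x$ primitive form finitely many conjugacy classes in $\Sp(H)[2]$. So by Theorem \ref{thm:unip} there is $e$ such that $\rho(\tau_x^{2^{e-1}})$ is unipotent for all of them. The matrix $\rho'(\tau_x^{2^{e-1}})$ is also unipotent. The two matrices have the same $N$-th power for some $N>0$, so they are equal. By (ii), $\rho$ and $\rho'$ agree on $\Sp(H)[2^e]$.
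\end{proof}

\begin{thm}\label{thm:level}
Let $k,g,n,e$ be as in Theorem \ref{thm:alg}. Let $m\ge1$ and $m_0=\gcd(m,2^e)$. Then the inclusion induces an isomorphism $H_k(\Br_n[m];\Q)\to H_k(\Br_n[m_0];\Q)$.
\end{thm}
\begin{proof}
Let $Q\supset\Sp(H)[2]$ be the image of $\Br_n$, and put $Q[m]=Q\cap\Sp(H)[m]$. Let $\Delta_0=\Sp(H)[2^e]$ and $\Delta_1=\Delta_0\cap Q[m]$. Since $\Sp(H)[m]\cdot\Delta_0=\Sp(H)[m_0]$ and $\Delta_0\subset Q$, the finite groups $Q[m]/\Delta_1$ and $Q[m_0]/\Delta_0$ coincide.

Apply (iii) to $E=H_q(\BI_n;\Q)$ and take coinvariants under this finite group. We find that
$$
H_p\big(Q[m];H_q(\BI_n;\Q)\big)\to H_p\big(Q[m_0];H_q(\BI_n;\Q)\big)
$$
is an isomorphism for $q\le k$ and $p\le k+1$. These are the $E^2$ terms of the Hochschild--Serre spectral sequences of $\Br_n[m]$ and $\Br_n[m_0]$ for the normal subgroup $\BI_n$. The range includes all terms of total degree at most $k$ and the sources of all differentials into them. So the map of abutments is an isomorphism in degree $k$.
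\end{proof}

For odd $m$ we have $m_0=1$. The rational homology of $\Br_n$ is that of a circle (see for example \cite[\S3.1]{CS}), which gives the last assertion of Theorem \ref{thm:B}. For $m\equiv2\pmod4$ we obtain instead the rational homology of the pure braid group.

\end{document}
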